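\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ux}{\mathbf x}
\newcommand{\uy}{\mathbf y}
\newcommand{\Lam}{\Lambda}
\newcommand{\BLam}{\mathbf\Lambda}
\newcommand{\cell}{\mathsf C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
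\newcommand{\pmn}{\par\medskip\noindent}

\title{Anderson localization in a continuous model with an alloy-type external potential, uniformly in the number of particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ particles in $\R^d$, $d\ge1$, with a repulsive finite-range interaction of any strength, in a random potential of alloy type. We prove that there is an energy $E^*>0$, independent of $N$, such that almost surely every $N$-particle Hamiltonian has pure point spectrum in $[0,E^*]$, with eigenfunctions decaying exponentially at one common rate. We also prove absence of transport below $E^*$ for all times, with constants and exceptional sets independent of $N$. At strong disorder $E^*$ can be taken arbitrarily large. At weak interaction it can be taken arbitrarily close to the top of the interval of one-particle localization.
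\end{abstract}

\section{Introduction. The $N$-particle Hamiltonian in the continuum}

\textbf{1A. The model.} We study the random operators
\begin{equation}\label{H}
H=H^{(N)}=\sum_{i=1}^N\bigl(-\Delta_i+gV(x_i;\omega)\bigr)+\sum_{i<j}U(x_i-x_j)
\quad\text{in }L^2(\R^{dN}),\qquad N=1,2,\dots
\end{equation}
Here $V\ge0$ is an alloy-type random potential, $g$ is its amplitude, and $U\ge0$ is an interaction of finite range. We write $h=H^{(1)}$.

Boutet de Monvel, Chulaevsky, Stollmann and Suhov \cite{BCSS09} treated exponential localization near the bottom of the spectrum for $N=2$. They followed the work on lattice models by Chulaevsky and Suhov \cite{CS09A,CS09B} and by Aizenman and Warzel \cite{AW09}. The continuous model with any fixed $N$ was then studied by Chulaevsky, Boutet de Monvel and Suhov \cite{CBS11}, Klein and Nguyen \cite{KN15}, and Fauser and Warzel \cite{FW15}.

All these proofs use induction on the number of particles. The energy interval, the decay rate and the admissible coupling constants that they produce depend on $N$. They therefore leave open the possibility that, in a given medium, the interval of localization shrinks to a point as particles are added. Aizenman and Warzel \cite{AW10} point out how quickly the bounds deteriorate with $N$, and ask for bounds that stay uniform in large systems, with positive density as the final aim.

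Results uniform in $N$ are known for the random XXZ spin chain. They were obtained in the droplet spectrum by Beaud and Warzel \cite{BW17} and by Elgart, Klein and Stolz \cite{EKS18}, and in any fixed energy interval by Elgart and Klein \cite{EK24,EK26}. That model is one-dimensional, its interaction is attractive, and a bound on the energy is a bound on the number of clusters of particles. The model \eqref{H} has no gap above the vacuum. An arbitrarily small energy can be shared by arbitrarily many clusters, each of arbitrary size.

This paper has two aims.

\pmn$\bullet$ \textbf{First}, we prove spectral localization for all the operators \eqref{H} in one interval $[0,E^*]$ and with one decay rate. We do so in each of the three usual regimes: low energy, strong disorder and weak interaction.

\pmn$\bullet$ \textbf{Second}, we prove a dynamical bound in which nothing depends on $N$. It is thus a statement about the Hamiltonian $\bigoplus_N H^{(N)}$ on Fock space, in infinite volume and for all times.

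\medskip
We use a Multi-Scale Analysis (MSA; cf.\ \cite{DK89,St01}) with no induction on the total number of particles. At every scale the hypothesis concerns all $N$ at once, but only energies at a small distance from the real axis. A Lifshitz tail estimate shows that at most $L^{1/10}$ particles of bounded total energy fit into a cube of size about $L$. These are few enough for their resonances to be counted, and they leave empty shells along which the remaining particles can be decoupled.

\pmn\textbf{Plan of the paper.}
\par\noindent$\triangleright$ Section~\ref{sec:res} contains resolvent inequalities with constants independent of $N$.
\par\noindent$\triangleright$ Section~\ref{sec:prob} contains the two probabilistic estimates. The second, which replaces the Wegner bounds, says that states with almost the same energy have almost the same density.
\par\noindent$\triangleright$ Section~\ref{sec:red} sets up the MSA and reduces the main theorem to an estimate at the initial scales.
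\par\noindent$\triangleright$ Sections~\ref{sec:few} and~\ref{sec:many} carry out the inductive step, first for few particles and then for any number. Section~\ref{sec:init} treats the initial scales.
\par\noindent$\triangleright$ Sections~\ref{sec:spec} and~\ref{sec:dyn} derive spectral localization and absence of transport from the MSA.

\pmn\textbf{1B. Basic notations.} For points of $\R^d$ and $\R^{dN}$, $|\cdot|$ is the max-norm. Distances and Lipschitz constants refer to this norm. Gradients are measured in the Euclidean norm, so a $1$-Lipschitz function $w$ has $|\nabla w|\le1$ whatever $N$ is. We write $\Lam_L(u)\subset\R^d$ and $\BLam_L(\uy)\subset\R^{dN}$ for open cubes of side $2L$, and $\cell(v)$, $\cell(\uy)$ for the half-open cells of side $1$ centered at lattice points. For $A\subset\R^d$, set
\[
A_r=\{x:\dist(x,A)<r\},\qquad \cN_A(\ux)=\#\{i:x_i\in A\}.
\]
Functions are identified with multiplication operators. For open $\Omega\subset\R^{dN}$, $H_\Omega$ is the operator \eqref{H} with Dirichlet conditions and $G_\Omega(z)=(H_\Omega-z)^{-1}$. Elements of $L^2(\Omega)$ are extended by zero. Finally, $\cB(E)$ is the set of Borel functions $F$ with $|F|\le\one_{[0,E]}$.

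\pmn\textbf{1C. Interaction and external field potentials.} Let $V(x;\omega)=\sum_{s\in\Z^d}V_s(\omega)\varphi_s(x)$. We assume the following, with constants $r_0,\kappa,C_0\ge1$ and $b\in(0,1]$.

\pmn\textbf{(D)} $U$ is measurable, even, bounded and non-negative, and $U(x)=0$ for $|x|>r_0$.

\pmn\textbf{(E1)} The $V_s$ are independent, non-negative and uniformly bounded.

\pmn\textbf{(E2)} The $\varphi_s\ge0$ are measurable, $\varphi_s(x)=0$ for $|x-s|>r_0$, and $1\le\sum_s\varphi_s\le\kappa$.

\pmn\textbf{(E3)} $\P\{V_s\in J\}\le C_0|J|^b$ for all $s$ and all intervals $J$.

\medskip
We take $g\ge1$. Since the $V_s$ may be as small as one likes, this includes arbitrarily weak disorder. We call $d,r_0,\kappa,C_0,b$ the \emph{basic parameters}. The size of $U$ is not among them.

\pmn\textbf{1D. Main result.}

\begin{Def}
We say that \emph{$N$-uniform localization} holds in $[0,E^*]$ if there are non-random $m>0$ and $L^*<\infty$ with the following two properties.

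\textbf{(S)} Almost surely, for every $N$, the spectrum of $H^{(N)}$ in $[0,E^*]$ is pure point, and each eigenfunction $\Psi$ with eigenvalue in $[0,E^*]$ satisfies
\[
\|\one_{\cell(\uy)}\Psi\|\le C_\Psi e^{-m|\uy|},\qquad \uy\in\Z^{dN}.
\]

\textbf{(T)} For every $u\in\Z^d$ and $L\ge L^*$ there is an event of probability at least $1-e^{-L^{1/60}}$ on which
\begin{equation}\label{T}
\bigl\|\cN_A^{1/2}F(H^{(N)})\phi\bigr\|^2\le\kappa\bigl\|\cN_{A'}^{1/2}\phi\bigr\|^2+e^{-L^{1/5}}\|\phi\|^2,\qquad A'=A_{L^{9/10}},
\end{equation}
for all $N$, all Borel sets $A\subset\Lam_L(u)$, all $F\in\cB(E^*)$ and all $\phi\in L^2(\R^{dN})$.
\end{Def}

\begin{Thm}\label{main}
Assume {\rm(D)} and {\rm(E1)--(E3)}. Then $N$-uniform localization holds in $[0,E^*]$ in each of the following cases.

{\rm(a)} \emph{Low energy.} $E^*>0$ is a constant depending only on the basic parameters.

{\rm(b)} \emph{Strong disorder.} $E^*>0$ is arbitrary and $g\ge g_0$, where $g_0$ depends only on $E^*$ and the basic parameters.

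{\rm(c)} \emph{Weak interaction.} For some $E_1>E^*$ and $C_1<\infty$ the one-particle operator satisfies
\begin{equation}\label{W}
\E\,Q(x,y)\le C_1e^{-|x-y|^{0.99}},\qquad Q(x,y):=\sup_{F\in\cB(E_1)}\|\one_{\cell(x)}F(h)\one_{\cell(y)}\|,
\end{equation}
for all $x,y\in\Z^d$, and $\|U\|_\infty\le u_0$. Here $u_0>0$ depends only on $E^*,E_1,C_1$ and the basic parameters.

In each case $m$ and $L^*$ depend only on the quantities listed.
\end{Thm}

\begin{Cor}
In each case of Theorem~\ref{main}, for all $u$ and all large $L$,
\[
\E\Bigl[\sup_N\sup_{F\in\cB(E^*)}\bigl\|\one_{\{\cN_{\Lam_L(u)}\ge1\}}F(H^{(N)})\one_{\{\cN_{\Lam_{2L}(u)}=0\}}\bigr\|\Bigr]\le2e^{-L^{1/60}}.
\]
Moreover, let $X_p=\sum_i(1+|x_i|)^p$ with $p>0$. Almost surely there is $C_p(\omega)<\infty$ such that
\[
\sup_{t\in\R}\bigl\|X_p^{1/2}e^{-itH^{(N)}}\one_{[0,E^*]}(H^{(N)})\phi\bigr\|\le C_p(\omega)\|X_p^{1/2}\phi\|\qquad\text{for all $N$ and $\phi$.}
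\]
\end{Cor}

\begin{proof}
The first bound follows from \eqref{T} with $A=\Lam_L(u)$. By the Borel--Cantelli lemma, \eqref{T} holds for $u=0$ and all $L=2^k$ with $k\ge k_0(\omega)$. Apply it to $\Lam_{2^{k_0}}(0)$ and to the shells $\Lam_{2^k}(0)\setminus\Lam_{2^{k-1}}(0)$, $k>k_0$. Multiply by $2^{kp}$, sum over $k$, and use $X_p\ge1$.
\end{proof}

\noindent\textbf{Remarks.} 1. The results pass to bosons and fermions by restriction. If the $V_s$ are identically distributed and $0$ lies in their support, the spectrum of every $H^{(N)}$ is almost surely $[0,\infty)$, as Weyl sequences with well separated particles show. So the theorem has content for every $N$.

2. If $\varphi_s=\one_{\cell(s)}$, then $\kappa=1$. In that case \eqref{T} says that the mean number of particles in $A$ never exceeds the mean number initially in $A'$, up to a small error independent of $N$ and of time.

3. Condition \eqref{W} is the standard output of the one-particle theory \cite{GK01,AENSS06}. For $d=1$, $\varphi_s=\one_{[s,s+1)}$ and i.i.d.\ $V_s$ with a bounded density, it holds for every $E_1$ \cite[Theorem 1.2]{HSS10}. Case (c) then covers any bounded energy interval at any disorder. For fixed $N$, the analogue of (c) is in \cite{FW15}.

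4. The theorem concerns a fixed interval of total energy, and makes no claim about states of positive density. We have not optimized the exponents in (T). For fixed $N$, in $N$-dependent regimes, \cite{KN15,FW15} give faster decay of the dynamical kernels.

\section{Resolvent inequalities}\label{sec:res}

Fix $\bar E\ge1$. All spectral parameters satisfy $\Rea z\le\bar E$. Unless we say otherwise, $C,c>0$ depend only on $\bar E$ and the basic parameters.

Let $\mathfrak h[\cdot]$ be the quadratic form of $H$. If $(H_\Omega-z)\phi=f$ and $\theta$ is real, bounded and Lipschitz, then testing the equation with $\theta^2\phi$ gives the Agmon identity
\begin{equation}\label{agmon}
\mathfrak h[\theta\phi]=\Rea z\,\|\theta\phi\|^2+\Rea\la\theta\phi,\theta f\ra+\bigl\||\nabla\theta|\phi\bigr\|^2 .
\end{equation}
For $X\subset\R^{dN}$ and a bounded $1$-Lipschitz function $w$, put $X^+=\{\dist(\cdot,X)<1\}$ and
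\[
[\phi]_{X,w}=\|\one_{X^+}e^w\phi\|+\|\one_{X^+}e^wf\|.
\]
Take $\theta=e^w(1-\dist(\cdot,X))_+$ in \eqref{agmon}. Since $V,U\ge0$, we get
\begin{equation}\label{cacc}
\|\one_Xe^w\nabla\phi\|\le C[\phi]_{X,w}.
\end{equation}

\subsection{The geometric resolvent inequality}

We use it in weak form, because second derivatives of our cutoffs would not be bounded uniformly in $N$.

\begin{Lem}[GRI]\label{GRI}
Let $\Omega'\subset\Omega$, $(H_\Omega-z)\phi=f$ and $(H_{\Omega'}-\bar z)\phi'=f'$. Let $\chi:\R^{dN}\to[0,1]$ be $1$-Lipschitz and vanish on $\Omega\setminus\Omega'$. If $\{0<\chi<1\}\subset X_1\cup X_2$ and $w_1,w_2$ are bounded and $1$-Lipschitz, then
\[
\bigl|\la f',\chi\phi\ra-\la\phi',\chi f\ra\bigr|\le C\sum_{k=1,2}[\phi]_{X_k,w_k}[\phi']_{X_k,-w_k}.
\]
\end{Lem}

\begin{proof}
We have $\chi\phi\in H^1_0(\Omega')$ and $\chi\phi'\in H^1_0(\Omega)$. Testing the two equations with these functions shows that the difference on the left equals $\int\nabla\chi\cdot(\phi\,\overline{\nabla\phi'}-\overline{\phi'}\,\nabla\phi)$. As $\nabla\chi=0$ a.e.\ outside $X_1\cup X_2$, the bound follows from \eqref{cacc}.
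\end{proof}

Except in Section~\ref{sec:many}, we use the single set $X_1=\{0<\chi<1\}$ with $w_1=0$. In the next two lemmas, $\rho\ge0$ is a $1$-Lipschitz function on $\R^{dN}$, $t\ge2$, $0<\delta\le1$, and $\chi_t=\min\{1,(t-\rho)_+\}$.

\begin{Lem}\label{cut}
Let $|\Ima z|\ge\delta$.

{\rm(i)} If $\Omega\cap\{\rho<t+2\}\subset\Omega'\subset\Omega$, then
$\|\one_{\rho\ge t+3}G_{\Omega'}(z)\one_{\rho\le1}\|\le C\delta^{-1}\|\one_{\rho\ge t}G_\Omega(z)\one_{\rho\le1}\|$.

{\rm(ii)} If $(H_\Omega-z)\phi$ vanishes on $\{\rho<t+2\}$, then $\|\one_{\rho\le t}\phi\|\le C\delta^{-1}\|\one_{t-1<\rho<t+2}\,\phi\|$.
\end{Lem}

\begin{proof}
Apply the GRI and the bound $\|\phi'\|\le\delta^{-1}\|f'\|$. For (i), take $\chi=\chi_{t+2}$, $f$ supported in $\{\rho\le1\}$ and $f'$ supported in $\{\rho\ge t+3\}$. For (ii), take $\Omega'=\Omega$, $\chi=\chi_{t+1}$ and $f'$ supported in $\{\rho\le t\}$.
\end{proof}

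\subsection{Passing to the real axis in a non-resonant domain}

\begin{Lem}\label{real}
Let $\Omega'=\Omega\cap\{\rho<t+6\}$, $E+\sqrt\delta\le\bar E$ and $\dist(E,\sigma(H_{\Omega'}))>2\sqrt\delta$. Suppose that, for some $\varepsilon\ge e^{-1/\delta}$,
\[
\|\one_{\rho\ge t}G_\Omega(\zeta)\one_{\rho\le1}\|\le\varepsilon\qquad\text{whenever }\Rea\zeta\le E+\sqrt\delta,\ |\Ima\zeta|\ge\delta .
\]
If $\Rea z=E$ and $(H_\Omega-z)\phi$ vanishes on $\Omega'$, then $\|\one_{\rho\le1}\phi\|\le C\delta^{-1}\varepsilon\,\|\one_{\rho<t+6}\phi\|$.
\end{Lem}

\begin{proof}
Let $T(\zeta)=\one_{\rho\ge t+3}G_{\Omega'}(\zeta)\one_{\rho\le1}$. By Lemma~\ref{cut}(i), $\|T(\zeta)\|\le C\delta^{-1}\varepsilon$ for the $\zeta$ in the hypothesis. On the rectangle $|\Rea\zeta-E|\le\sqrt\delta$, $|\Ima\zeta|\le\delta$, the function $T$ is analytic and $\|T\|\le\delta^{-1/2}$. The modulus of $e^{-(\zeta-E)^2/\delta^2}$ is at most $e$ on the horizontal sides, at most $e^{1-1/\delta}$ on the vertical sides, and at least $1$ where $\Rea\zeta=E$. The maximum principle, applied to the product of these two functions, gives $\|T(\zeta)\|\le C\delta^{-1}\varepsilon$ on the whole line $\Rea\zeta=E$. Now apply the GRI with $\chi=\chi_{t+5}$ and $f'$ supported in $\{\rho\le1\}$.
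\end{proof}

\section{Lifshitz tails and rigidity of almost degenerate states}\label{sec:prob}

Let $\lambda(\Lam)$ be the lowest eigenvalue of $h$ on a cube $\Lam$ with Neumann conditions. Since $V,U\ge0$,
\begin{equation}\label{number}
\mathfrak h[\phi]\ge\lambda(\Lam)\,\|\cN_\Lam^{1/2}\phi\|^2\qquad\text{for all $N$ and }\phi\in H^1(\R^{dN}).
\end{equation}
The following estimate is standard (cf.\ \cite{St01}).

\begin{Lem}\label{lif}
If $0<\lambda\le c$ and $R\ge\lambda^{-1/2}$, then $\P\{\lambda(\Lam_R(u))<\lambda\}\le CR^d\exp(-c\lambda^{-d/2})$.
\end{Lem}

\begin{proof}
Call $\cell(v)$ high if $V_s\ge t_0$ whenever $|s-v|\le r_0+1$. Then $gV\ge t_0$ on $\cell(v)$. By (E3) we can fix $t_0>0$ so that each cell is high with probability at least $1/2$. A cube of side $a\ge C$ contains $ca^d$ cells for which these events are independent. By Hoeffding's inequality, with probability at least $1-e^{-ca^d}$ the union $X$ of its high cells has volume at least $ca^d$. The Poincar\'e inequality then gives $\|\phi\|^2\le C(a^2\|\nabla\phi\|^2+\|\one_X\phi\|^2)$ on this cube. So its lowest Neumann eigenvalue is at least $c_1a^{-2}$, with some $c_1\le1$. Divide $\Lam_R(u)$ into equal cubes whose side lies between $\frac12(c_1/\lambda)^{1/2}$ and $(c_1/\lambda)^{1/2}$, and use Neumann bracketing.
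\end{proof}

A \emph{box} is a product of finitely many open cubes of $\R^d$. For a finite family $\cF$ of boxes, possibly with different numbers of factors, let $H_\cF=\bigoplus_{\Omega\in\cF}H_\Omega$. The \emph{local density} at $s\in\Z^d$ is
\[
\nu_s(\ux)=\sum_i\varphi_s(x_i).
\]

\begin{Def}
The family $\cF$ is \emph{$(\tau,\eta)$-rigid} if
\[
|\la\phi,\nu_s\phi\ra-\la\phi',\nu_s\phi'\ra|\le\eta
\]
for all $s\in\Z^d$, all intervals $I\subset[0,\bar E+1]$ of length at most $\tau$, and all unit vectors $\phi,\phi'$ in the range of $\one_I(H_\cF)$.
\end{Def}

The next lemma is related to the Hellmann--Feynman estimate of Dietlein and Elgart \cite[Lemma 3.1]{DE21} for a cluster of eigenvalues. Our proof uses concavity and does not need the cluster to be isolated.

\begin{Lem}\label{rigid}
Suppose that each box in $\cF$ has at most $n$ factors, all contained in one cube $\Lam_R(u)$ with $R\ge1$. Put $K=|\cF|(CR)^{dn}$. Then $H_\cF$ has at most $K$ eigenvalues in $[0,\bar E+1]$, and
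\[
\P\{\cF\text{ is not $(\tau,\eta)$-rigid}\}\le CR^dnK^2\eta^{-1}(\tau/\eta)^b .
\]
\end{Lem}

\begin{proof}
The eigenvalue count follows by comparison with the Dirichlet Laplacian.

Only $CR^d$ sites $s$ matter. Fix one of them and condition on all $V_{s'}$ with $s'\ne s$. With $t=gV_s$ we have $H_\cF=H(t):=H(0)+t\nu_s$, where $0\le\nu_s\le\kappa n$. For $t\in\R$, let $e_1(t)\le e_2(t)\le\dots$ be the eigenvalues of $H(t)$. By the Ky Fan principle, $\Sigma_p(t)=e_1(t)+\dots+e_p(t)$ is the minimum of the traces of $H(t)$ over $p$-dimensional subspaces. Hence $\Sigma_p$ is concave, with slopes in $[0,p\kappa n]$.

Suppose that rigidity at $s$ fails for some $t\ge0$, with an interval $I$ and vectors satisfying $\la\phi',\nu_s\phi'\ra>\la\phi,\nu_s\phi\ra+\eta$. Let $p\le K$ be the least index with $e_p(t)\in I$, and let $\xi=4\tau/\eta$. As a trial subspace at $t+\xi$, take the span of $\phi$ and the first $p-1$ eigenvectors of $H(t)$. At $t-\xi$, do the same with $\phi'$. This gives
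\[
\Sigma_p(t+\xi)+\Sigma_p(t-\xi)-2\Sigma_p(t)\le2\tau-\xi\eta=-\xi\eta/2 .
\]
So the mean slope of $\Sigma_p$ on $[t,t+\xi]$ is smaller by at least $\eta/2$ than its mean slope on $[t-\xi,t]$. For a given $p$, there can be at most $2K\kappa n/\eta$ such points $t$ at mutual distances $\ge2\xi$. All the exceptional $t$ are therefore covered by $2K^2\kappa n/\eta$ intervals of length $4\xi$. It remains to use (E3) and $g\ge1$.
\end{proof}

\section{Reduction of the localization problem to the MSA}\label{sec:red}

Let $L_0$ be large, depending on $\bar E$ and the basic parameters. Let $E^*>0$ and $E^+$ satisfy $E^*+L_0^{-1}\le E^+\le\bar E$. Every real $L\ge L_0$ is a scale, and the scales $L<L_0^2$ are called \emph{initial}. Put
\[
n_L=\lfloor L^{1/10}\rfloor,\quad R_L=10(n_L+2)L,\quad \delta_L=e^{-L^{1/4}},\quad\eta_L=e^{-L^{1/9}},\quad \ell=\sqrt L,\quad m=\tfrac18L_0^{-1/20}.
\]
When $L$ is understood, we write $n$ and $R$ for $n_L$ and $R_L$. For initial scales set $m_L=4m$ and $E_L=E^+$. For the other scales set
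\[
m_L=m_\ell-2\ell^{-1/6},\qquad E_L=E_\ell-\sqrt{\delta_\ell}.
\]
The total loss in $m_L$ is at most $4L_0^{-1/6}$, and in $E_L$ at most $2\sqrt{\delta_{L_0}}$. So for all $L$,
\[
2m\le m_L\le4m\le\tfrac12,\qquad E_L\ge E^*+(2L_0)^{-1}.
\]
The spectral parameters at scale $L$ range over
\[
\cZ_L=\{z:\Rea z\le E_L,\ |\Ima z|\ge\delta_L\}.
\]
This set is invariant under conjugation and under the shifts $z\mapsto z-\mu$, $\mu\ge0$.

Given $u\in\Z^d$ and $L$, put $a_j=3(j+1)L$, $a_j'=a_j+2L$ and $D_j=\Lam_{a_j'}(u)$. The \emph{few-particle bound} at $(u,L)$ is the following statement.

\pmn\textbf{(FP)} For all $1\le i\le j\le n$, all $y\in\Z^d$ with $|y-u|\le a_j+1$, all $0\le t\le2L$ and all $z\in\cZ_L$,
\[
\bigl\|\one_{|x_i-y|\le1}\,G_{D_j^{\,j}}(z)\,\one_{|x_i-y|\ge t}\bigr\|\le\exp(L^{5/7}-m_Lt).
\]

Let $\cF_L(u)$ consist of the boxes $D^j$ and $\Lam_{\ell+6}(v)\times D^{j-1}$. Here $1\le j\le n$, $D=\Lam_{kL}(u)$ with an integer $1\le k\le R/L$, and $v\in\Z^d$ satisfies $\Lam_{\ell+6}(v)\subset D$.

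\begin{Def}
For an initial scale $L$, a point $u\in\Z^d$ is \emph{$L$-good} if (G1) below and (FP) hold. For $L\ge L_0^2$, it is $L$-good if (G1)--(G3) hold. Otherwise it is \emph{$L$-bad}.

\textbf{(G1)} $\lambda(\Lam_R(u))\ge L^{-1/20}$.

\textbf{(G2)} $\cF_L(u)$ is $(4\sqrt{\delta_\ell},\eta_L)$-rigid.

\textbf{(G3)} $\Lam_R(u)$ does not contain $n$ $\ell$-bad points at mutual distances $\ge4R_\ell$.
\end{Def}

\begin{Thm}\label{reduct}
Suppose that, for all initial scales $L$ and all $u\in\Z^d$,
\begin{equation}\label{prob}
\P\{u\text{ is $L$-bad}\}\le e^{-L^{1/50}}.
\end{equation}
Then $N$-uniform localization holds in $[0,E^*]$, with decay rate $m$.
\end{Thm}

The hypothesis is verified in Section~\ref{sec:init}. The theorem is proved in Sections~\ref{sec:spec} and~\ref{sec:dyn} from two statements, which are the probabilistic and deterministic parts of the MSA.

\begin{Lem}\label{allscales}
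If \eqref{prob} holds for the initial scales, then it holds for all $L\ge L_0$.
\end{Lem}

\begin{proof}
By induction, the event that $u$ is $L$-good depends only on the $V_s$ with $|s-u|<2R_L$. Assume \eqref{prob} at scale $\ell$. By independence, (G3) fails with probability at most $(CR^de^{-\ell^{1/50}})^n\le e^{-n}$. By Lemma~\ref{rigid}, (G2) fails with probability at most $e^{Cn\log L}\eta_L^{-2}\delta_\ell^{b/2}\le e^{-cL^{1/8}}$. By Lemma~\ref{lif}, (G1) fails with probability at most $CR^de^{-cL^{1/40}}$. The sum of the three bounds is less than $e^{-L^{1/50}}$.
\end{proof}

An \emph{$L$-weight at $u$} is a function $w:\R^{dN}\to[0,m_LL]$ such that
\[
|w(\ux)-w(\uy)|\le m_L\max\{|x_i-y_i|:\ x_i\in\Lam_{2L}(u)\text{ or }y_i\in\Lam_{2L}(u)\},
\]
where $\max\varnothing=0$. In particular, $w$ does not depend on the positions of the particles outside $\Lam_{2L}(u)$.

\begin{Thm}\label{msa}
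Let $u$ be $L$-good, and let $D\supset\Lam_R(u)$ be an open cube or $\R^d$. Then for every $N$, every $L$-weight $w$ at $u$ and every $z\in\cZ_L$,
\[
\|e^wG_{D^N}(z)e^{-w}\|\le e^{L^{5/6}}.
\]
\end{Thm}

For example, let $\rho=|x_i-u|$ or $\rho=\min_i|x_i-u|$. Then $m_L(L-\rho)_+$ is an $L$-weight. After taking adjoints, the theorem gives
\begin{equation}\label{tag}
\|\one_{\rho\ge L}G_{D^N}(z)\one_{\rho\le1}\|\le\varepsilon_L:=e^{L^{5/6}-m_L(L-1)},\qquad z\in\cZ_L .
\end{equation}
Note that $\varepsilon_L\ge e^{-1/\delta_L}$, as required in Lemma~\ref{real}.

Theorem~\ref{msa} follows by induction from two implications. Section~\ref{sec:few} shows that the theorem at scale $\ell$, together with (G2) and (G3), implies (FP) at scale $L$. Section~\ref{sec:many} shows that (FP) and (G1) imply the theorem at scale $L$.

\section{Cubes with few particles}\label{sec:few}

Let $L\ge L_0^2$, let $u$ be $L$-good, and assume Theorem~\ref{msa} at scale $\ell$. Fix $j,y,t,z$ as in (FP). By symmetry we may take $i=1$. Write $D=D_j$ and $E=\Rea z$.

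Call $v\in\Z^d$ \emph{interior} if $\Lam_{R_\ell}(v)\subset D$. For interior $v$, put $\Omega_v=\Lam_{\ell+6}(v)\times D^{j-1}$. Call $v$ \emph{resonant} if $\dist(E,\sigma(H_{\Omega_v}))\le2\sqrt{\delta_\ell}$.

\begin{Lem}\label{fewres}
The resonant points are covered by at most $2\kappa n$ cubes of side $6\ell$.
\end{Lem}

\begin{proof}
Let $v_1,\dots,v_M$ be a maximal family of resonant points at mutual distances $\ge3\ell$. Let $\psi_k$ be a normalized eigenfunction of $H_{\Omega_{v_k}}$ with eigenvalue within $2\sqrt{\delta_\ell}$ of $E$. The sets $S_k=\Z^d\cap\Lam_{\ell+6+r_0}(v_k)$ are disjoint, and $\sum_{s\in S_k}\nu_s\ge1$ on $\Omega_{v_k}$ by (E2). By (G2),
\[
\sum_{s\in S_k}\la\psi_1,\nu_s\psi_1\ra\ge\sum_{s\in S_k}\la\psi_k,\nu_s\psi_k\ra-|S_k|\eta_L\ge\tfrac12 .
\]
Summing over $k$ and using $\sum_s\nu_s\le\kappa n$, we get $M\le2\kappa n$.
\end{proof}

\begin{proof}[Proof of {\rm(FP)}]
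Let $\phi=G_{D^j}(z)f$, where $\|f\|=1$ and $f$ is supported in $\{|x_1-y|\ge t\}$. Call $v$ \emph{regular} if it is interior, $\ell$-good and not resonant. If $v$ is regular and $|v-y|+\ell+6\le t$, then \eqref{tag} at scale $\ell$ and Lemma~\ref{real} give
\begin{equation}\label{step}
\|\one_{|x_1-v|\le1}\phi\|\le C\delta_\ell^{-1}\varepsilon_\ell\,\|\one_{|x_1-v|<\ell+6}\phi\|.
\end{equation}

Put $t_k=k(\ell+9)$ and $\Phi_k=\|\one_{|x_1-y|\le t_k}\phi\|$, so that $\Phi_k\le\Phi_{k+1}\le\delta_L^{-1}$. Consider the indices $k\ge1$ with $t_{k+1}\le t$. Suppose that all $v$ with $\bigl||v-y|-t_k\bigr|\le3$ are regular. Then Lemma~\ref{cut}(ii) and \eqref{step} yield
\[
\Phi_k\le CL^d\delta_L^{-1}\delta_\ell^{-1}\varepsilon_\ell\,\Phi_{k+1}\le e^{2\ell^{5/6}-m_\ell(\ell+9)}\Phi_{k+1}\le e^{-m_L(\ell+9)}\Phi_{k+1}.
\]
Here we used $\delta_L^{-1}=e^{\ell^{1/2}}$.

We now count the remaining indices. By (G3), the $\ell$-bad points in $D$ lie in fewer than $n$ cubes of side $8R_\ell\le Cn\ell$. The resonant points are covered as in Lemma~\ref{fewres}. A point that is not interior satisfies $|v-y|>2L-R_\ell-1$, while $t\le2L$. So at most $Cn^2$ indices are lost, and
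\[
\Phi_1\le\delta_L^{-1}\exp(Cn^2\ell-m_Lt).
\]
Since $n^2\ell\le L^{7/10}$ and $7/10<5/7$, this proves (FP).
\end{proof}

\section{Cubes with arbitrarily many particles}\label{sec:many}

In this section we assume (G1) and (FP) at $(u,L)$. Fix $D,N,w$ as in Theorem~\ref{msa}, and write $G=G_{D^N}$. Let $\rho_j(\ux)$ be the $j$th smallest of the numbers $|x_i-u|$. These functions are $1$-Lipschitz. We set $\rho_0=0$, and $\rho_j=\infty$ for $j>N$.

\subsection{Crowded configurations}

The set of \emph{crowded} configurations is $\Xi=\{\rho_{n+1}<R-2L\}$. They are energetically forbidden.

\begin{Lem}\label{crowd}
For $z\in\cZ_L$ we have $\|\cN_{\Lam_R(u)}^{1/2}\one_\Xi\,e^wG(z)e^{-w}\|\le L$.
\end{Lem}

\begin{proof}
We may assume $N>n$. Let $\phi=G(z)f$ with $\|e^wf\|=1$, so that $\|\phi\|\le\delta_L^{-1}$. Put
\[
\alpha=\min\{L,(R-L-\rho_{n+1})_+\},\qquad\theta=e^{w-L}(e^\alpha-1).
\]
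Then $0\le\theta\le e^w$ and $|\nabla\theta|\le2\theta+e^{-L/2}$, because $w\le L/2$. By \eqref{number}, (G1) and \eqref{agmon},
\[
L^{-1/20}\|\cN_{\Lam_R(u)}^{1/2}\theta\phi\|^2\le(\bar E+8)\|\theta\phi\|^2+\|\theta\phi\|+2e^{-L}\delta_L^{-2}\le(\bar E+9)\|\theta\phi\|^2+1 .
\]
Where $\theta\ne0$ we have $\cN_{\Lam_R(u)}\ge n+1\ge L^{1/10}$. So $(\bar E+9)\|\theta\phi\|^2$ is at most half of the left side. Since $\theta\ge e^w/2$ on $\Xi$, the lemma follows.
\end{proof}

\subsection{Decoupling along an empty shell}

For $0\le j\le\min(n,N)$, let
\[
\Omega_j=D^N\cap\{\rho_j<a_j',\ \rho_{j+1}>a_j'+r_0\},\qquad\Gamma=\exp(2L^{5/7}).
\]

\begin{Lem}\label{dec}
For $z\in\cZ_L$,
\[
\|e^{-w}G_{\Omega_j}(z)e^{w}\|\le\Gamma,\qquad\|\one_{\rho_j>a_j'-2}\,G_{\Omega_j}(z)\one_{\rho_j<a_j}\|\le\Gamma e^{-2m_LL}.
\]
\end{Lem}

\begin{proof}
For $j=0$, the weight $w$ is constant on $\Omega_0$ and the second operator is zero. Let $j\ge1$. The set $\Omega_j$ is a disjoint union of open pieces, labeled by the set of $j$ particles that lie in $D_j$. On each piece these particles do not interact with the others. So the Hamiltonian there is $H_{D_j^{\,j}}\otimes1+1\otimes H'$ with $H'\ge0$, and the functions $w$, $\rho_j$ depend only on the particles in $D_j$. By the spectral theorem for $H'$ and the shift invariance of $\cZ_L$, it is enough to prove both bounds for $G_{D_j^{\,j}}(z)$.

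For the first bound, consider two cells $\cell(\ux),\cell(\uy)\subset\R^{dj}$. If $w(\ux)\ne w(\uy)$, there is an index $i$ such that $x_i$ or $y_i$ lies in $\Lam_{2L}(u)$ and $|w(\ux)-w(\uy)|\le m_L\min(L,|x_i-y_i|)$. Apply (FP) or its adjoint with $t=\min(L,|x_i-y_i|)-1$. We get
\[
\|\one_{\cell(\ux)}e^{-w}G_{D_j^{\,j}}(z)e^w\one_{\cell(\uy)}\|\le Ce^{L^{5/7}}.
\]
If $w(\ux)=w(\uy)$, the same bound follows from $|\Ima z|\ge\delta_L$. Now sum over the at most $(CR)^{2dn}$ pairs of cells.

For the second bound, split $\{\rho_j>a_j'-2\}$ according to the first index $i$ with $|x_i-u|>a_j'-2$. Split $\{\rho_j<a_j\}$ according to the cell that contains $x_i$. Each of the resulting $CnR^d$ terms is bounded by (FP) with $t=2L-3$.
\end{proof}

\subsection{End of the inductive step}

\begin{proof}[Proof of Theorem~\ref{msa}]
Let $\phi=G(z)f$ with $\|e^wf\|=1$. Put
\[
\Theta_j=\{\rho_j<a_j\},\qquad M_j=\|\one_{\Theta_j}e^w\phi\|,\qquad 0\le j\le n+1 .
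\]
We must bound $M_0=\|e^w\phi\|$. Since $\Theta_{n+1}\subset\Xi$, Lemma~\ref{crowd} gives $M_{n+1}\le L$. We claim that
\begin{equation}\label{down}
M_j\le C\Gamma(1+M_{j+1}),\qquad0\le j\le n .
\end{equation}
This implies $M_0\le(2C\Gamma)^{n+1}L\le e^{L^{5/6}}$, because $\frac57+\frac1{10}<\frac56$.

To prove \eqref{down} we may assume $j\le N$. A configuration in $\Theta_j\setminus\Theta_{j+1}$ has exactly $j$ particles in $\Lam_{a_j}(u)$ and no other particle in $\Lam_{a_{j+1}}(u)$. Let $f'\in L^2(D^N)$ be supported in this set, with $\|e^{-w}f'\|=1$. Then $\|f'\|\le e^{m_LL}$. Apply the GRI with $\Omega=D^N$, $\Omega'=\Omega_j$, $\phi'=G_{\Omega_j}(\bar z)f'$ and
\begin{gather*}
\chi=\min\{1,(a_j'-\rho_j)_+,(\rho_{j+1}-a_j'-r_0)_+\},\\
X_1=\{\rho_j>a_j'-1\},\quad w_1=0,\qquad X_2=\{\rho_{j+1}<a_j'+r_0+1\},\quad w_2=w .
\end{gather*}
We have $\chi f'=f'$, and $f'$ vanishes on $X_1^+\cup X_2^+$. Moreover $X_2^+\subset\Theta_{j+1}$, since $a_{j+1}=a_j'+L$. By Lemma~\ref{dec},
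\begin{gather*}
|\la\phi',\chi f\ra|\le\Gamma,\qquad[\phi]_{X_1,0}[\phi']_{X_1,0}\le2\delta_L^{-1}\Gamma e^{-m_LL}\le\Gamma,\\
[\phi]_{X_2,w}[\phi']_{X_2,-w}\le(M_{j+1}+1)\Gamma .
\end{gather*}
Hence $|\la f',\phi\ra|\le C\Gamma(1+M_{j+1})$. Taking the supremum over $f'$ bounds $\|\one_{\Theta_j\setminus\Theta_{j+1}}e^w\phi\|$, and \eqref{down} follows.
\end{proof}

\section{The initial scales}\label{sec:init}

We verify \eqref{prob} for $L_0\le L<L_0^2$ in the three cases of Theorem~\ref{main}. By Lemma~\ref{lif}, (G1) fails with probability at most $\frac12e^{-L^{1/50}}$.

Cases (a) and (b) use the Combes--Thomas argument \cite{CT73}. Suppose that
\begin{equation}\label{gap}
\lambda(\Lam_R(u))\ge2E^+\ge L_0^{-1/10}.
\end{equation}
Then $H_{D_j^{\,j}}\ge2E^+$ and $(4m)^2\le E^+/2$. Identity \eqref{agmon} with $\theta=\exp(4m\min(t,|x_i-y|))$ gives $\|\theta\phi\|\le(2/E^+)\|\theta f\|$. So the norm in (FP) is at most $4L_0^{1/10}e^{-4m(t-1)}$, and (FP) holds.

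\pmn\textbf{(a) Low energy.} Take $\bar E=1$ and $E^+=2E^*=\frac12L_0^{-1/10}$. Since $L<L_0^2$, (G1) implies \eqref{gap}.

\pmn\textbf{(b) Strong disorder.} Take $\bar E=E^+=E^*+1$ and fix $L_0$, which does not depend on $g$. Both (G1) and \eqref{gap} hold if $gV_s\ge2\bar E$ whenever $|s-u|\le R+r_0$. This fails with probability at most $CR^dg^{-b}$. For large $g$, that is less than $e^{-L^{1/50}}$ at all initial scales.

\pmn\textbf{(c) Weak interaction.} Take $\bar E=\max(1,E_1)$ and $E^+=(E^*+E_1)/2$. Constants, including $L_0$, may now depend on $E^*,E_1,C_1$. By \eqref{W} and Markov's inequality,
\[
\sum_{|x-u|\le R}\ \sum_{x'\in\Z^d}Q(x,x')\,e^{|x-x'|^{0.99}/2}\le\delta_L^{-1}
\]
outside an event of probability $CR^d\delta_L\le\frac12e^{-L^{1/50}}$. We show that this inequality implies (FP).

Let $y$ be as in (FP), and let $\rho(x)=|x-y|$ and $t\ge4$. The inequality gives $\|\one_{\rho\ge t}F(h)\one_{\rho\le1}\|\le C\delta_L^{-1}e^{-t^{0.99}/2}$ for all $F\in\cB(E_1)$. For $z\in\cZ_L$ and $T=t^{0.99}/(4\bar E)$, write
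\[
(h-z)^{-1}=\int_0^Te^{-s(h-z)}\,ds+\frac{e^{-T(h-z)}}{h-z}\one_{[0,E_1]}(h)+\frac{e^{-T(h-z)}}{h-z}\one_{(E_1,\infty)}(h),
\]
and place this between $\one_{\rho\ge t}$ and $\one_{\rho\le1}$. By the Gaussian bound $\|\one_Xe^{-sh}\one_Y\|\le e^{-\dist(X,Y)^2/(4s)}$, the first term is at most $Te^{T\bar E-(t-1)^2/(4T)}$. The second is at most $C\delta_L^{-2}e^{T\bar E-t^{0.99}/2}$. The third is at most $\delta_L^{-1}e^{-T(E_1-E^+)}$. The total is at most $C\delta_L^{-2}e^{-ct^{0.99}}$.

By Lemma~\ref{cut}(i), the Dirichlet resolvent of $h$ on $D_j$ obeys the bound $C\delta_L^{-3}e^{-ct^{0.99}}$ for $7\le t\le2L$. For $t<7$ this bound is trivial. When $U=0$, the same bound holds for the norm in (FP), by the spectral theorem for the other $j-1$ particles.

Let $u_0=e^{-3L_0^2}$. Switching on $U$ changes the resolvent by at most $n^2u_0\delta_L^{-2}\le e^{-2L}$ in norm. Finally, $t\le2L_0^2$ implies $ct^{0.99}\ge c(2L_0^2)^{-1/100}t\ge4mt$. This proves (FP).

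\medskip
\emph{Theorem~\ref{main} is now reduced to Theorem~\ref{reduct}, whose proof occupies the two appendices.}

\section{Appendix A. Proof of Theorem~\ref{reduct}: the spectrum}\label{sec:spec}

We adapt the argument of von Dreifus and Klein \cite{DK89}. It is enough to prove (S) for each fixed $N$, with the rate $m$ of Section~\ref{sec:red}. By Lemmas~\ref{allscales} and~\ref{rigid} and the Borel--Cantelli lemma, almost surely the following hold for all large integers $L$:

(i) every $v\in\Z^d$ with $|v|\le2L^2$ is $L$-good;

(ii) the family $\{\BLam_{L+6}(\uy):\uy\in\Z^{dN},\ |\uy|\le2L^2\}$ is $(4\sqrt{\delta_L},L^{-d-1})$-rigid.

\smallskip
We use a standard fact about Schr\"odinger operators with bounded potentials \cite[Section C.5]{Si82}. For spectrally almost every $E$, the equation $H\Psi=E\Psi$ has a solution $0\ne\Psi\in H^2_{\rm loc}$ for which $\psi(\uy):=\|\one_{\cell(\uy)}\Psi\|$ is polynomially bounded. Fix any such solution with $E\in[0,E^*]$. Square integrable eigenfunctions are included.

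Call $\uy$ resonant at scale $L$ if $\dist(E,\sigma(H_{\BLam_{L+6}(\uy)}))\le2\sqrt{\delta_L}$. Let $|\uy|\le2L^2$ be non-resonant, and put $\rho(\ux)=|\ux-\uy|$. By (i) and \eqref{tag}, applied to each particle, Lemma~\ref{real} holds with $\Omega=\R^{dN}$, $t=L$, $\delta=\delta_L$ and $\varepsilon=N\varepsilon_L$. Apply it to $\Psi$ multiplied by a smooth compactly supported function equal to $1$ on $\BLam_{L+6}(\uy)$. Since $m_L\ge2m$, we obtain, for large $L$,
\begin{equation}\label{iter}
\psi(\uy)\le e^{-\frac32m(L+7)}\max_{|\uy'-\uy|\le L+7}\psi(\uy').
\end{equation}

Choose $\uy_0$ with $\psi(\uy_0)>0$. By \eqref{iter} and polynomial boundedness, $\uy_0$ is resonant for all large $L$. Let $3L\le|\uy|\le2L^2$. Pick $i$ with $|y_i|\ge3L$, and put $S=\Z^d\cap\Lam_{L+6+r_0}(y_i)$. For large $L$, the function $\sum_{s\in S}\nu_s$ is at least $1$ on $\BLam_{L+6}(\uy)$ and vanishes on $\BLam_{L+6}(\uy_0)$. As $|S|L^{-d-1}<1$, (ii) shows that $\uy$ is not resonant.

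Given a large $\uy$, take $L=\lceil|\uy|^{1/2}\rceil$. We can iterate \eqref{iter} $\lfloor(|\uy|-3L)/(L+7)\rfloor$ times without leaving the region $3L\le|\uy'|\le2|\uy|$. Hence $\psi(\uy)\le C_\Psi e^{-m|\uy|}$.

So spectrally almost every $E\in[0,E^*]$ is an eigenvalue. There are only countably many eigenvalues, and (S) follows. \qed

\section{Appendix B. Proof of Theorem~\ref{reduct}: absence of transport}\label{sec:dyn}

A sum over eigenfunctions would produce constants depending on $N$. We show instead that the time averages of the local densities converge in operator norm, uniformly in $N$, and we use their limits as conserved quantities. The construction of local integrals of motion by time averaging was proposed by Chandran, Kim, Vidal and Abanin \cite{CKVA15}.

In this section $G=G_{\R^{dN}}$. Constants may also depend on $L_0$, and $L$ is large in terms of these constants.

\subsection{Averaged observables}

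Fix a $2L_0$-Lipschitz function $\gamma$ with $\one_{[0,E^*]}\le\gamma\le\one_{[-1,E^*+1/(2L_0)]}$. For $0<\delta\le1$, define a map $\cV_\delta$ from $L^2(\R^{dN})$ to $L^2(\R;L^2(\R^{dN}))$, and the average of a bounded operator $O$, by
\[
(\cV_\delta\phi)(E)=\bigl(\delta\gamma(E)/\pi\bigr)^{1/2}G(E+i\delta)\phi,\qquad\cM_\delta(O)=\cV_\delta^*O\cV_\delta .
\]
If $\gamma$ were replaced by $1$, then $\cM_\delta(O)$ would be the Abel mean of $e^{itH}Oe^{-itH}$ over times of order $1/\delta$. Let $\gamma_\delta$ be the Poisson integral of $\gamma$ at height $\delta$. Then
\begin{equation}\label{poisson}
\cV_\delta^*\cV_\delta=\gamma_\delta(H)\le1,\qquad|\gamma_\delta-\gamma|\le C\sqrt\delta .
\end{equation}
If $J,J'\subset\R$ are at distance at least $\tau$, then
\begin{equation}\label{far}
\|\one_J(H)\cM_\delta(O)\one_{J'}(H)\|\le C\|O\|(\delta/\tau)^{1/2}.
\end{equation}
Indeed, each $E$ is at distance $\ge\tau/2$ from $J$ or from $J'$, and the Poisson kernel has mass at most $C\delta/\tau$ outside $[-\tau/2,\tau/2]$. Split the integral over $E$ accordingly and use the Cauchy--Schwarz inequality. Both \eqref{poisson} and \eqref{far} hold with any self-adjoint operator in place of $H$.

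Let $u$ be $L$-good and $\delta\ge\delta_L$, and let $\Xi$ be as in Section~\ref{sec:many}. Lemma~\ref{crowd} with $w=0$, and its adjoint, give
\begin{equation}\label{tails}
\|\cN_{\Lam_R(u)}^{1/2}\one_\Xi\cV_\delta\|+\|\cV_\delta\one_\Xi\cN_{\Lam_R(u)}^{1/2}\|\le CL\sqrt\delta .
\end{equation}

\begin{Lem}\label{cauchy}
Let $s\in\Z^d$, and suppose that all lattice points of $\Lam_R(s)$ are $L$-good. Then, for all $N$ and all $\delta,\delta'\in[\delta_L,\delta_\ell]$,
\[
\|\cM_\delta(\nu_s)-\cM_{\delta'}(\nu_s)\|\le\sqrt{\eta_L}.
\]
\end{Lem}

\begin{proof}
\emph{Step 1: removing crowded configurations.} Take $u=s$ in the definition of $\Xi$, and put $\tilde\nu=\min(\nu_s,\kappa n)$. Then $0\le\nu_s-\tilde\nu\le\kappa\cN_{\Lam_R(s)}\one_\Xi$. By \eqref{tails},
\[
\|\cM_\delta(\nu_s)-\one_{\Xi^c}\cM_\delta(\tilde\nu)\one_{\Xi^c}\|\le CL^2\sqrt{\delta_\ell},
\]
and likewise for $\delta'$.

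Consider the shells $Y_p=\{4pL\le|x-s|<4(p+1)L\}$, $1\le p\le2n+1$. They lie in $\Lam_{R-2L}(s)$, so a configuration in $\Xi^c$ occupies at most $n$ of them. Divide $\Xi^c$ into at most $2^{2n+1}$ classes according to the set of occupied shells. Let $f$ and $f'$ be unit vectors, each supported in one class. There is a shell $Y_p$ that is empty for both classes.

\emph{Step 2: inserting a wall.} Let
\[
D=\Lam_{(4p+2)L}(s),\qquad W=\{(4p+2)L\le|x-s|\le(4p+2)L+r_0\},\qquad\Omega'=(\R^d\setminus W)^N .
\]
Put $\varrho(\ux)=\min_i\dist(x_i,W)$. Each lattice point $v$ within distance $3$ of $W$ is $L$-good and satisfies $\Lam_L(v)\subset Y_p$. Apply the adjoint of \eqref{tag} with $\rho=\min_i|x_i-v|$, and sum over these $v$. We get $\|\one_{\varrho<2}G(z)f\|\le CR^d\varepsilon_L\le e^{-mL}$ for $z\in\cZ_L$. The GRI with $\chi=\min(1,\varrho)$ then gives
\[
\|G(z)f-G_{\Omega'}(z)f\|\le C\delta_L^{-1}e^{-mL},
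\]
and likewise for $f'$. So in $\la f',\cM_\delta(\tilde\nu)f\ra$ we may replace $H$ by $H_{\Omega'}$, with an error less than $\eta_L$.

The operator $H_{\Omega'}$ is a direct sum, indexed by the set of particles that lie in $D$. The vectors $f,f'$ belong to summands with $j\le n$ such particles. On these summands $\tilde\nu=\nu_s$, which vanishes if $j=0$. For $j\ge1$ the Hamiltonian is $H_{D^j}\otimes1+1\otimes H'$ with $H'\ge0$, and $\nu_s$ acts on the first factor. By the spectral theorem for $H'$, it remains to study the operator $O_\delta$ obtained from $\cM_\delta(\nu_s)$ by replacing $H$ with $H_{D^j}+\mu$, uniformly in $\mu\ge0$.

\emph{Step 3: the finite system.} Let $\Pi=\one_{[0,\bar E+1]}(H_{D^j})$. By Lemma~\ref{rigid}, its rank is at most $K=e^{Cn\log L}$. Since $\gamma_\delta\le\delta$ on $[\bar E+1,\infty)$, we have $\|O_\delta-\Pi O_\delta\Pi\|\le Cn\sqrt\delta$. Let $\psi_k$ be an orthonormal eigenbasis of the range of $\Pi$, with eigenvalues $e_k$. There are three kinds of matrix elements $\la\psi_k,O_\delta\psi_l\ra$.
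\begin{itemize}
\item If $k=l$, the element equals $\la\psi_k,\nu_s\psi_k\ra\gamma_\delta(e_k+\mu)$. By \eqref{poisson}, this is within $Cn\sqrt\delta$ of a number independent of $\delta$.
\item If $|e_k-e_l|>\sqrt{\delta_\ell}$, its modulus is at most $Cn\delta_\ell^{1/4}$, by \eqref{far}.
\item If $k\ne l$ and $|e_k-e_l|\le\sqrt{\delta_\ell}$, its modulus is at most $|\la\psi_k,\nu_s\psi_l\ra|$. This is at most $\eta_L$, by (G2) applied to $(\psi_k\pm e^{i\beta}\psi_l)/\sqrt2$ with a suitable phase $\beta$.
\end{itemize}
As $n\delta_\ell^{1/4}\le\eta_L$, we conclude that $\|O_\delta-O_{\delta'}\|\le CK\eta_L$.

Summing over the pairs of classes gives $\|\cM_\delta(\nu_s)-\cM_{\delta'}(\nu_s)\|\le e^{Cn\log L}\eta_L$. This is less than $\sqrt{\eta_L}$, because $\frac1{10}<\frac19$.
\end{proof}

\subsection{Conserved densities and the proof of (T)}

Fix $u$ and $L$. We work on the event that, for every $L'\in\{L,L^2,L^4,\dots\}$, all lattice points of $\Lam_{2R_{L'}}(u)$ are $L'$-good. This event does not depend on $N$. By Lemma~\ref{allscales}, its probability is at least $1-e^{-L^{1/60}}$.

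Let $s\in\Z^d\cap\Lam_{2L}(u)$. By Lemma~\ref{cauchy} at the scales $L^2,L^4,\dots$, the norm limit $q_s=\lim_{\delta\downarrow0}\cM_\delta(\nu_s)\ge0$ exists, and
\begin{equation}\label{q}
\|q_s-\cM_{\delta_L}(\nu_s)\|\le2\exp(-\tfrac12L^{2/9}).
\end{equation}
By \eqref{far}, $\one_{(-\infty,a]}(H)\,q_s\,\one_{[a',\infty)}(H)=0$ whenever $a<a'$. Letting $a'\downarrow a$, we see that $q_s$ commutes with the spectral projections of $H$.

From now on $\delta=\delta_L$, $\cV=\cV_\delta$, $\cM=\cM_\delta$ and $r=\frac13L^{9/10}$. For a non-empty Borel set $B\subset\Lam_{L+2r}(u)$, put $P^B_k=\one_{\{\cN_B\ge k\}}$, so that $\cN_B=\sum_{k\ge1}P_k^B$. For $k\le N$, let $w$ be $m_L$ times the $k$th largest of the numbers $(r-\dist(x_i,B))_+$. This is an $L$-weight at $u$. It equals $m_Lr$ where $\cN_B\ge k$, and it vanishes where $\cN_{B_r}<k$. Since $e^{L^{5/6}-m_Lr}\le\delta$, Theorem~\ref{msa} and its adjoint give
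\begin{equation}\label{conf}
\|P_k^B\,\cV\,(1-P_k^{B_r})\|\le\delta,\qquad\|(1-P_k^{B_r})\,\cV\,P_k^B\|\le\delta .
\end{equation}
Note also that $\sum_{k>n}P_k^B\le\cN_{\Lam_R(u)}\one_\Xi$.

Let $\|\phi\|=1$. The first bound in \eqref{conf} gives $\|P_k^B\cV\phi\|^2\le\|P_k^{B_r}\phi\|^2+3\delta$. Sum this over $k\le n$ and use \eqref{tails} for $k>n$. We get
\begin{equation}\label{upper}
\la\phi,\cM(\cN_B)\phi\ra\le\la\phi,\cN_{B_r}\phi\ra+CL^2\delta .
\end{equation}

Next let $\psi=F(H)\phi$ with $F\in\cB(E^*)$. The second bound in \eqref{conf} gives $\|(1-P_k^{B_r})\cV\psi\|^2\le\|(1-P_k^B)\psi\|^2+3\delta$. By \eqref{poisson}, $\|\cV\psi\|^2\ge\|\psi\|^2-C\sqrt\delta$. Therefore
\[
\|P_k^B\psi\|^2\le\|P_k^{B_r}\cV\psi\|^2+C\sqrt\delta .
\]
Since $\gamma_\delta\ge\frac12$ on $[0,E^*]$, we can write $\psi=\cV^*\cV\psi'$ with $\|\psi'\|\le2$. Then \eqref{tails} gives $\|\cN_{\Lam_R(u)}^{1/2}\one_\Xi\psi\|\le CL\sqrt\delta$, which controls the terms with $k>n$. Hence
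\begin{equation}\label{lower}
\la\psi,\cN_B\psi\ra\le\la\psi,\cM(\cN_{B_r})\psi\ra+CL^2\sqrt\delta .
\end{equation}

Finally, let $A\subset\Lam_L(u)$ be a non-empty Borel set. Put
\[
S=\{s\in\Z^d:\dist(s,A)<r+r_0\},\qquad \nu=\sum_{s\in S}\nu_s,\qquad q=\sum_{s\in S}q_s .
\]
By (E2), $\cN_{A_r}\le\nu\le\kappa\cN_{A_{2r}}$. Since $q\ge0$ commutes with $F(H)$ and $|F|\le1$, we have $\la\psi,q\psi\ra\le\la\phi,q\phi\ra$. Let $\epsilon=CL^{d+2}\exp(-\frac12L^{2/9})$. Using \eqref{lower}, \eqref{q} and \eqref{upper}, we obtain
\begin{align*}
\la\psi,\cN_A\psi\ra&\le\la\psi,\cM(\nu)\psi\ra+\epsilon\le\la\psi,q\psi\ra+2\epsilon\le\la\phi,q\phi\ra+2\epsilon\\
&\le\kappa\la\phi,\cM(\cN_{A_{2r}})\phi\ra+3\epsilon\le\kappa\la\phi,\cN_{A_{3r}}\phi\ra+4\epsilon .
\end{align*}
As $\frac29>\frac15$, this gives \eqref{T} for $L\ge L^*$. Theorems~\ref{reduct} and~\ref{main} are proved. \qed

\begin{thebibliography}{AENSS06}

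\bibitem[AENSS06]{AENSS06} M. Aizenman, A. Elgart, S. Naboko, J. Schenker, G. Stolz: \emph{Moment analysis for localization in random Schr\"odinger operators.} Invent. Math. \textbf{163}, 343--413 (2006).

\bibitem[AW09]{AW09} M. Aizenman, S. Warzel: \emph{Localization bounds for multiparticle systems.} Commun. Math. Phys. \textbf{290}, 903--934 (2009).

\bibitem[AW10]{AW10} M. Aizenman, S. Warzel: \emph{Complete dynamical localization in disordered quantum multi-particle systems.} XVIth International Congress on Mathematical Physics, World Scientific (2010); arXiv:0909.5432.

\bibitem[BW17]{BW17} V. Beaud, S. Warzel: \emph{Low-energy Fock-space localization for attractive hard-core particles in disorder.} Ann. Henri Poincar\'e \textbf{18}, 3143--3166 (2017).

\bibitem[BCSS09]{BCSS09} A. Boutet de Monvel, V. Chulaevsky, P. Stollmann, Y. Suhov: \emph{Anderson localization in a two-particle continuous model with an alloy-type external potential.} Preprint, arXiv (July 2009).

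\bibitem[CKVA15]{CKVA15} A. Chandran, I. H. Kim, G. Vidal, D. A. Abanin: \emph{Constructing local integrals of motion in the many-body localized phase.} Phys. Rev. B \textbf{91}, 085425 (2015).

\bibitem[CBS11]{CBS11} V. Chulaevsky, A. Boutet de Monvel, Y. Suhov: \emph{Dynamical localization for a multi-particle model with an alloy-type external random potential.} Nonlinearity \textbf{24}, 1451--1472 (2011).

\bibitem[CS09A]{CS09A} V. Chulaevsky, Y. Suhov: \emph{Eigenfunctions in a two-particle Anderson tight binding model.} Commun. Math. Phys. \textbf{289}, 701--723 (2009).

\bibitem[CS09B]{CS09B} V. Chulaevsky, Y. Suhov: \emph{Multi-particle Anderson localisation: induction on the number of particles.} Math. Phys. Anal. Geom. \textbf{12}, 117--139 (2009).

\bibitem[CT73]{CT73} J. M. Combes, L. Thomas: \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators.} Commun. Math. Phys. \textbf{34}, 251--270 (1973).

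\bibitem[DE21]{DE21} A. Dietlein, A. Elgart: \emph{Level spacing and Poisson statistics for continuum random Schr\"odinger operators.} J. Eur. Math. Soc. \textbf{23} (2021); arXiv:1712.03925.

\bibitem[DK89]{DK89} H. von Dreifus, A. Klein: \emph{A new proof of localization in the Anderson tight binding model.} Commun. Math. Phys. \textbf{124}, 285--299 (1989).

\bibitem[EK24]{EK24} A. Elgart, A. Klein: \emph{Localization in the random XXZ quantum spin chain.} Forum Math. Sigma \textbf{12} (2024).

\bibitem[EK26]{EK26} A. Elgart, A. Klein: \emph{Many-body localization for the random XXZ spin chain in fixed energy intervals.} arXiv:2602.01441 (2026).

\bibitem[EKS18]{EKS18} A. Elgart, A. Klein, G. Stolz: \emph{Many-body localization in the droplet spectrum of the random XXZ quantum spin chain.} J. Funct. Anal. \textbf{275}, 211--258 (2018).

\bibitem[FW15]{FW15} M. Fauser, S. Warzel: \emph{Multiparticle localization for disordered systems on continuous space via the fractional moment method.} Rev. Math. Phys. \textbf{27} (2015); arXiv:1402.5832.

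\bibitem[GK01]{GK01} F. Germinet, A. Klein: \emph{Bootstrap multiscale analysis and localization in random media.} Commun. Math. Phys. \textbf{222}, 415--448 (2001).

\bibitem[HSS10]{HSS10} E. Hamza, R. Sims, G. Stolz: \emph{A note on fractional moments for the one-dimensional continuum Anderson model.} J. Math. Anal. Appl. \textbf{365} (2010); arXiv:0907.4771.

\bibitem[KN15]{KN15} A. Klein, S. Nguyen: \emph{Bootstrap multiscale analysis and localization for multi-particle continuous Anderson Hamiltonians.} J. Spectr. Theory \textbf{5} (2015); arXiv:1311.4220.

\bibitem[Si82]{Si82} B. Simon: \emph{Schr\"odinger semigroups.} Bull. Amer. Math. Soc. \textbf{7}, 447--526 (1982).

\bibitem[St01]{St01} P. Stollmann: \emph{Caught by Disorder.} Birkh\"auser (2001).

\end{thebibliography}
\end{document}
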